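\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\setminus}
\newcommand{\vt}{\vartheta}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title[Polynomial realization of open books]{Real polynomial maps with prescribed open books, at the origin and at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every fibered knot in $S^n$, for $n=4$ or $n\ge 6$, is the link of an isolated critical point of a real polynomial map $\bR^{n+1}\to\bR^2$. Its open book is also induced by $\Psi/\|\Psi\|$ on all large spheres, for some polynomial map $\Psi$. In any codimension $2\le p\le n/2$, we obtain the same conclusions for every open book with connected binding whose class in $\pi_n(V_{n+1,p})$ vanishes.
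\end{abstract}

\maketitle

\section{Introduction}

Milnor \cite[Theorem 11.2]{Mi} showed that the link of an isolated critical point of a real polynomial map $(\bR^{n+1},0)\to(\bR^p,0)$ is the binding of an open book on $S^n$, and he noted that examples are hard to find. Large spheres were treated by Ara\'ujo dos Santos, Chen and Tib\u ar \cite{ACT}. Suppose that the zero set of a polynomial map $\Psi$ has codimension $p$ at infinity and meets $\Sing\Psi$ in a bounded set. They prove that $\Psi/\|\Psi\|$ then induces an open book on all large spheres exactly when its Milnor set $M(\Psi/\|\Psi\|)$ is bounded. Their examples come from weighted homogeneous, semi-tame and Newton non-degenerate maps. Both theories lead to the same question: \emph{which open books come from polynomials?}

The main general construction is due to Looijenga \cite{Lo}. It realizes the open books which are equivariant for the antipodal map, in particular the connected sum of any open book with a suitably oriented copy of itself. It was used in \cite{CL} and \cite{AHSS} to find the dimensions in which non-trivial singularities exist. More examples come from sums of singularities \cite{KN} and from mixed polynomials, see the survey \cite{Se}. Akbulut and King \cite{AK} realize all knots by \emph{weakly} isolated singularities, but these may have critical points off the zero set and need not give a fibration. For $S^3$, Benedetti and Shiota \cite{BS} conjectured that all fibered links occur, see e.g. \cite{Pe}, \cite{Bo}. That case is not considered here. To our knowledge, there was no $n\ge4$ for which all fibered knots in $S^n$ were known to occur.

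We call an open book \emph{polynomial} if it is realized both at an isolated critical point and at infinity, in each case by the normalized map itself (Definition \ref{d:poly}). We show that an open book on $S^n$ with connected binding of codimension $p\ge2$ is polynomial under either of the following conditions:

\medskip
\noindent (i). $p=2$, $n=4$ or $n\ge6$, and the page has odd Euler characteristic (Theorem \ref{t:main}),

\noindent (ii). $n\ge 2p$, and its Stiefel class in $\pi_n(V_{n+1,p})$ is zero (Corollary \ref{c:zero}).
\medskip

The parity condition in (i) holds whenever $n$ is even or the binding is a homotopy sphere. Therefore, \emph{for $n=4$ and all $n\ge6$, a knot in $S^n$ is the link of a real isolated critical point if and only if it is fibered} (Corollary \ref{c:knots}).

The difficulty is that the leading terms of a polynomial are symmetric under sign changes of the variables, while a knot need not have any symmetry. We put the knot in one orthant and arrange that its symmetric images are cut into small pieces, which are scattered over the other orthants. If the Stiefel class vanishes, these pieces can be completed to \emph{trivial} open books (Proposition \ref{p:family}). The resulting configuration is made algebraic in Proposition \ref{p:alg}. For $p=2$, the Stiefel class is removed by explicit mixed polynomials (\S\ref{s:classes}).

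The use of monomial scales and orthants is inspired by Viro's patchworking \cite{Vi}. The idea of resolving a degenerate point differently on its two sides, by a small odd term, appears in Bode's work \cite{Bo}. For $p=2$ and odd $n$, the Stiefel class is the enhanced Milnor number of Neumann and Rudolph \cite{NR}.

\begin{exam}
For $k\ge2$, the $k$-twist spin of a classical knot is a fibered knot in $S^4$, whose page is the punctured $k$-fold cyclic branched cover \cite{Ze}. By Theorem \ref{t:main}, each of these $3$-manifolds is the Milnor fibre of an isolated critical point $(\bR^5,0)\to(\bR^2,0)$, and the page at infinity of a polynomial map $\bR^5\to\bR^2$.
\end{exam}

\section{Admissible maps and open books on spheres}

Throughout, $m=n+1$ and $n\ge2p\ge4$. For a point $y$ of $\bR^n$ or $\bR^m$ we write $\pi(y)=y'=(y_1,\dots,y_p)$ and $y''=(y_{p+1},\dots,y_{2p})$. The Euclidean norm is $\|\cdot\|$ and the maximum norm is $|\cdot|$.

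\subsection{Admissible maps}

\begin{defn}
A smooth map $g:N\to\bR^p$ is \emph{admissible} if
\[ L_g(y):\bR\oplus T_yN\to\bR^p,\qquad (e,v)\mapsto e\,g(y)+dg_y(v),\]
is onto for all $y\in N$. Two admissible maps are \emph{isotopic} if a smooth path of admissible maps, stationary outside a compact set, joins them.
\end{defn}

Admissibility means that $0$ is a regular value and that $g/\|g\|$ is a submersion off the \emph{binding} $K=g^{-1}(0)$. It is preserved if $g$ is multiplied by a positive function. If $N=S^n$ and $K\neq\emptyset$, then $(K,g/\|g\|)$ is a higher open book with smooth binding in the sense of \cite[\S2.1]{ACT}, and all such open books arise in this way. Given an isotopy $g_s$, solve $\partial_sg_s+L_{g_s}(e_s,v_s)=0$ and integrate $v_s$. This shows that $g_0$ and $g_1$ differ by an ambient isotopy and a positive factor.

\begin{defn}\label{d:poly}
An admissible map $g$ on $S^n$ is \emph{polynomial} if there are polynomial maps $f,\Psi:\bR^m\to\bR^p$ such that:
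\begin{enumerate}
\item[(a)] $f(0)=0$, $f$ is a submersion on a punctured neighbourhood of $0$, and its restrictions to all small spheres centred at $0$ are admissible and isotopic to $g$;
\item[(b)] $\Sing\Psi$ is bounded, and the restrictions of $\Psi$ to all large spheres centred at $0$ are admissible and isotopic to $g$. In particular $M(\Psi/\|\Psi\|)$ is bounded.
\end{enumerate}
\end{defn}

\subsection{Charts}\label{ss:charts}
The \emph{trivial} open book is $U=\pi_{|S^n}$. We say that $(N,g)$ \emph{embeds} in $(N_1,g_1)$ if there is a codimension zero embedding $\iota$ with $g_1\circ\iota=\phi g$, where $\phi>0$. A \emph{chart} is an embedding of a compact convex neighbourhood of $0$ in $(\bR^n,\pi)$. Every point of a binding is the centre of a chart, of either orientation.

Stereographic projection identifies $U$, minus a point of its binding, with $(\bR^n,\pi)$. Together with dilations this gives:

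\smallskip
\noindent (C1) \emph{$U$, minus a neighbourhood of a point of its binding, embeds in any chart.}
\smallskip

By inverting a chart, an open book can be represented up to isotopy by a \emph{long} map, i.e. an admissible map on $\bR^n=S^n\m\{\infty\}$ which equals $\pi$ outside a compact set. After a dilation, a long map can be implanted in any chart. Two charts of $U$ with the same orientation are joined by a path of charts: shrink them, connect their $1$-jets, and interpolate the coordinate functions. Hence:

\smallskip
\noindent (C2) \emph{Implanting a long map $g$ in a chart of a map isotopic to $U$ gives $g$ or its mirror image, up to isotopy.}

\subsection{The Stiefel class and switches}\label{ss:switch}
Let $V\simeq V_{m,p}$ be the space of linear surjections $\bR^m\to\bR^p$. It is $(n-p)$-connected. Since $\bR\oplus T_yS^n=\bR^m$, an admissible map $g$ on $S^n$ has a \emph{Stiefel class} $\gamma(g)=[L_g]\in\pi_n(V)$. This is an isotopy invariant, and $\gamma(U)=0$.

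\begin{defn}
A \emph{switch} is a polynomial map $G(v,\tau):\bR^n\times\bR\to\bR^p$ such that:
\begin{enumerate}
\item[(a)] $G$ is weighted homogeneous of degree $3$, where $\tau$ has weight $2$ and the $v_l$ have weights $\ge1$;
\item[(b)] $\Lambda_G=(G,d_vG):\bR\oplus\bR^n\to\bR^p$ is onto at every $(v,\tau)\ne0$.
\end{enumerate}
We denote by $\delta(G)\in\pi_n(V)$ the class of $\Lambda_G$ on the unit sphere.
\end{defn}

Put $B_r=\{\|v\|\le r\}$. Since $G(\cdot,0)$ is admissible off $0$, the following holds for all small $\tau_0>0$. The map $G(v,\tau(v))$ is admissible on $B_3$ for every \emph{profile} $\tau(v)$, i.e. every function of $C^1$-norm at most $10\tau_0$ which is a non-zero constant on $B_1$. The profiles with a given sign on $B_1$ and a given germ at the boundary form a convex set, so they give isotopic maps.

A \emph{switch ball} of $g$ is an embedded copy of $(B_2,G(\cdot,-\tau_0))$. To \emph{flip} it is to replace $-\tau_0$ by a profile which equals $-\tau_0$ near $\partial B_2$ and is positive on $B_1$. If the embedding preserves orientation, the flip changes $\gamma$ by the difference class $\pm\delta(G)$, where the sign depends only on conventions.

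\section{Polynomial realization. General results}

\begin{thm}\label{t:general}
Let $g:S^n\to\bR^p$ be admissible, with binding $K$ and $\gamma(g)=0$. Let $D\subset S^n$ be a closed $n$-ball, a neighbourhood of which embeds in $U$. Suppose that the interior of $D$ contains a point $\infty\in K$ and finitely many (possibly no) disjoint switch balls which avoid $\infty$. Assume that:

\smallskip
\noindent {\rm(*)} with at most one exception, each component of $K\m D$ has the form $K_1\m D$, where $K_1$ is a component of $K$ which is a $2$-torus and avoids $\infty$.
\smallskip

Then the map obtained from $g$ by flipping all the switch balls is polynomial.
\end{thm}

Taking a small chart for $D$, we get:

\begin{cor}\label{c:zero}
For $n\ge2p\ge4$, every admissible map $g:S^n\to\bR^p$ with non-empty connected binding and $\gamma(g)=0$ is polynomial. \qed
\end{cor}

The proof of Theorem \ref{t:general} occupies this section. We first normalize. We may assume that the embedding of $D$ in $U$ preserves orientation, and we use it near $\infty$ to make $g$ a long map. By the disc theorem, the embedding extends to a diffeomorphism $h$ of $\bR^n$ which is isotopic to the identity with compact support. Put
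\[ T=\pi\circ h,\qquad C=S^n\m D.\]
After multiplying $g$ by a positive function, we have $g=T$ outside a compact subset of $C$. After a compactly supported isotopy, $\overline C\subset(-1,1)^n$ and the switch balls lie in $\Gamma=(4,5)^n$.

\subsection{Extending the germs of $g$ to trivial open books}

\begin{lem}\label{l:formal}
There are a $1$-form $\omega$ and a smooth family of linear surjections $a_s(y):\bR^n\to\bR^p$, $s\in[0,1]$, such that $a_0=dg+g\otimes\omega$ and $a_1=dT$, with $\omega=0$ and $a_s=dT$ outside a compact subset of $C$.
\end{lem}

\begin{proof}
All homotopies in this proof have compact support in $C$. Since $\gamma(g)=\gamma(T)=0$ and $V$ is simply connected, there is a homotopy $L_s:\bR^n\to V$ from $L_g$ to $L_T$. The space $E=\{(L,e)\in V\times S^n\mid Le=0\}$ is a fibre bundle over each factor. As $T$ is a submersion, $\ker L_T$ has a unit section $e_1$ with positive first coordinate. Lift $L_s$ to a homotopy $(L_s,e_s)$ in $E$ ending at $(L_T,e_1)$. We shall modify it so that $e_s$ never takes the value $o=(-1,0)$.

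If $e_0(y)=o$, then $y\in K$. Over $K$ we have $\ker L_g=\bR\oplus TK$, so $e_0$ and $o$ are two sections of a bundle of $k$-spheres over the oriented $k$-manifold $K$, where $k=n-p\ge2$. Make them transversal. In a chart centred at an intersection point, $e_0$ is proportional to $(-1,y',u(y))$. Thus the intersection number and the local degree of $e_0:\bR^n\to S^n$ both equal the index of $u_{|K}$, up to universal signs. These indices have sum zero, because $e_0$ is homotopic to $e_1$.

Their sum over a torus $K_1$ as in (*) is also zero. Indeed, trivialize $\ker L_g$ over $\bR^n$. Then $e_0:K_1\to S^2$ has degree zero since it extends to $\bR^n$. The section $o$ has degree zero since a nowhere vanishing tangent field deforms it to $-o$. Hence the indices have sum zero on each component of $K\cap C$. By Hopf's theorem, a homotopy of sections over $K$ removes all intersections. We extend it to $\bR^n$ and attach it at $s=0$.

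Now $(y,s)\mapsto e_s(y)$ avoids $o$ outside a compact subset of $C\times(0,1)$, and so defines an element of $\pi_{n+1}(S^n)=\bZ/2$. If this element is non-zero, we attach at $s=0$ one more homotopy of sections. Over $K$, we take it to be a loop supported in a small ball and representing a generator of $\pi_{k+1}(S^k)$. This adds to the preimage of $o$ a non-trivially framed circle, and kills the element. We may thus deform the map off $o$ relative to the boundary, and lift this deformation through $E\to S^n$.

Write $e_s=(e_s^0,v_s)$. Since $e_s\ne o$, a partition of unity gives $1$-forms $\omega_s$ with $e_s^0-\omega_s(v_s)>0$, which vanish for $s=1$ and outside a compact subset of $C$. The graph of $\omega_s$ is a hyperplane complementary to $e_s\in\ker L_s$. So $a_s(v)=L_s(\omega_s(v),v)$ is onto, and we take $\omega=\omega_0$.
\end{proof}

\begin{lem}\label{l:H}
There are $\delta>0$, $R\ge6$ and a smooth map $H:\bR^n\times\bR^n\to\bR^p$ such that each $H(y,\cdot)$ is admissible, and
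\[H(y,x)=\begin{cases} g(x)&\text{if } |x-y|\le\delta,\\ \pi(x)&\text{if } |x|\ge R,\\ T(x)&\text{if } |y|\ge2.\end{cases}\]
\end{lem}

\begin{proof}
Choose $s:\bR^n\to[0,1]$ equal to $0$ near $0$ and to $1$ outside a compact set, with $(1+|v|)\|ds\|$ small. Choose $\theta:\bR^n\to(0,1]$ equal to a constant $\theta_0$ for $|y|\le1$ and to $1$ for $|y|\ge2$. Set
\[\Theta_y(v)=T(y)+\frac{T(y+\theta(y)v)-T(y)}{\theta(y)}+(1-s(v))(g-T)(y)+\big(a_{s(v)}(y)-dT_y\big)v.\]
If $y\in C$ and $v$ lies in the support of $1-s$, then $d_v\Theta_y$ is close to $a_{s(v)}(y)$, provided that $\theta_0$ is small. Elsewhere it equals $dT_{y+\theta v}$. So $\Theta_y$ is a submersion.

For large $v$ we have $\Theta_y(v)=\pi(y+v)+(\theta(y)^{-1}-1)(\pi-T)(y)$. We remove the last term by a slowly varying cut-off in $v$. Let $\chi$ be a bump function equal to $1$ near $0$. After multiplication by $\exp(-\chi(v)\omega_y(v))$, the map $\Theta_y$ has the same $1$-jet at $v=0$ as $g(y+v)$. Finally we add $\chi(v/\delta_1)(g(y+v)-\Theta_y(v))$, whose $C^1$-norm in $v$ is $O(\delta_1)$.

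For small $\delta_1$ the result is admissible, and none of these modifications affects $\Theta_y(v)=T(y+v)$ for $|y|\ge2$. Put $H(y,x)=\Theta_y(x-y)$.
\end{proof}

\subsection{Coloured families}
Given a mesh $\ell>0$, we give the interval $((k-1)\ell,k\ell)$ and its points the \emph{colour} $i\in\{1,\dots,m\}$ with $i\equiv k \bmod m$. Multiples of $\ell$ have no colour.

\begin{defn}
A \emph{coloured family} consists of long maps $g_\e$, indexed by the subsets $\e\subset\{1,\dots,m\}$, such that the germ of $g_\e$ at any $y$ depends only on the intersection of $\e$ with the set of colours of $y_1,\dots,y_n$.
\end{defn}

The index $\e$ will label an orthant of $\bR^m$. Since $m>n$, some colour is missing at each point $y$. This is the only symmetry that our polynomials will need.

\begin{pro}\label{p:family}
For small $\ell$ there is a coloured family such that all $g_\e$ equal $g$ on $\Gamma$, $g_\emptyset$ is isotopic to $g$ relative to $\Gamma$, and $g_\e$ is isotopic to $\pi$ for every $\e\ne\emptyset$.
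\end{pro}

\begin{proof}
Enlarge $R$ so that an isotopy $h_u$ from $h$ to the identity is supported in $\{|x|<R\}$. We shall choose small constants $\alpha$, $\kappa$, $\ell$, in this order.

Let $w:[0,1]\to\bR$ be smooth, zero near the ends, non-decreasing on $[0,\frac13]$ and on $[\frac23,1]$, with $w(\frac13)=R+6=-w(\frac23)$. Let $w_i:\bR\to\bR$ be a copy of $w$, with rescaled argument, on each interval of colour $i$ contained in $[-3,3]$, and zero elsewhere. Let $S_i:\bR\to[-m,m]$ be smooth, with derivative $1/\ell$ outside the middle thirds of the intervals of colour $i$. We apply $w_i$ and $S_i$ to vectors coordinatewise.

Fix $\e$ and put $Z(y)=y+\sum_{i\in\e}w_i(y)$. Remove from $\bR$ the open middle thirds of those intervals in $[-3,3]$ whose colour is in $\e$. A \emph{cell} is a product of $n$ components of the remaining set. On a cell, $Z$ is a diffeomorphism onto a box, and $|Z|\ge R+3$ on the boundary. Moreover $J=dZ$ is diagonal there, with $J\ge I$ and $0\le dw_i\le J$ for $i\in\e$.

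Choose the following cut-off functions on $\bR^n$, with values in $[0,1]$:
\begin{itemize}
\item $\chi_1(y)$ equals $1$ for $|y|\le2.2$ and $0$ for $|y|\ge2.5$;
\item $\chi_2(x)$ equals $1$ for $|x|\le R+1$ and $0$ for $|x|\ge R+2$;
\item $\psi(x)$ equals $0$ near $0$ and $1$ for $|x|\ge\delta/2$;
\item $\chi_3$ has compact support, equals $1$ for $|y|\le R+3$, and $\|d\chi_3\|\sup|w|\ll\kappa$;
\item $\chi_4$ has compact support, vanishes on $\Gamma$, and equals $1$ near $\operatorname{supp}\chi_3\m(3.5,5.5)^n$. We take $d(\chi_4y'')$ bounded independently of $\kappa$.
\end{itemize}
Define $g^\flat_\e$ on $\bR^n$, and $\Phi$ on the cells, by
\[ g^\flat_\e(y)=y'+\chi_3(y)\sum_{i\in\e}w_i(y')+\kappa\chi_4(y)y'',\qquad
\Phi=Z+\alpha\,\chi_1(y)\chi_2(Z)\sum_{i\in\e}\psi(w_i(y))S_i(y).\]
Let $\Omega$ be the set of points of cells at which $|Z|\le R+2$. On $\Omega$ we have $|y|\le R+2$. Set
\[ g_\e(y)=H(y,\Phi(y))+\kappa\chi_4(y)y''\ \text{ on }\Omega,\qquad g_\e=g_\e^\flat\ \text{ elsewhere.}\]
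The two formulas agree on the part of a cell where $R+2\le|Z|\le R+3$, so $g_\e$ is smooth. If no coordinate of $y$ has colour $i$, then near $y$ the construction does not depend on whether $i\in\e$. We also have $g_\emptyset=g+\kappa\chi_4y''$, and $g_\e=g$ on $\Gamma$. Letting $\kappa$ decrease to $0$ gives the isotopy from $g_\emptyset$ to $g$.

\smallskip
\emph{Admissibility.} The map $g^\flat_\e$ is a submersion. Indeed, where $\chi_4$ is locally $1$ its $y''$-derivative is invertible, and elsewhere its middle term vanishes and its $y'$-derivative is invertible. The same argument applies while the middle term, and then $\kappa$, are scaled to zero. So $g_\e^\flat$ is isotopic to $\pi$.

On a cell we have $d\Phi=J+\lambda I+AJ$, where
\[\lambda=\frac{\alpha}{\ell}\,\chi_1\chi_2\sum_{i\in\e}\psi(w_i)\ge0\]
and $\|A\|=O(\alpha)$ uniformly in $\ell$. For small $\alpha$ this gives
\begin{equation}\label{e:inv}
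\|d\Phi^{-1}\|\le\frac{2}{1+\lambda}.
\end{equation}
Use $x=\Phi(y)$ as local coordinates on $\Omega$. The $1$-jet of $g_\e$ differs from that of $H(y,\cdot)$, with $y$ frozen, by $\partial_yH\circ d\Phi^{-1}+O(\kappa)$. If $\partial_yH\ne0$, then $|y|\le2$, $|x|\le R$ and $|x-y|\ge\delta$. Since $|\Phi-Z|\le m^2\alpha$, it follows that $\chi_1=\chi_2=1$ and that $\psi(w_i(y))=1$ for some $i\in\e$. Hence $\lambda\ge\alpha/\ell$. By \eqref{e:inv}, the difference of the jets is $O(\ell/\alpha+\kappa)$ everywhere on $\Omega$.

For $|x|\le R+3$, the $1$-jets of all the maps $H(y,\cdot)$ and $\pi\circ h_u$ lie in a compact subset of $V$ which is independent of $\alpha,\kappa,\ell$. So $g_\e$ is admissible.

\smallskip
\emph{Triviality.} Let $\e\ne\emptyset$. A cell which meets $\{|y|\le2\}$ then has sides at most $m\ell$. Choose a point $y_*$ in it, and move the first argument of $H$ linearly from $y$ to $y_*$. This argument moves by at most $m\ell$, so the preceding estimate remains valid. Next move the constant $y_*$ out of $\{|y|\le2\}$. No term $\partial_yH$ occurs during this step.

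On all cells we have now reached $T\circ\Phi+\kappa\chi_4y''$. Deform $T$ to $\pi$ through the maps $\pi\circ h_u$, and then let $\alpha$ decrease to $0$. By \eqref{e:inv}, all these maps are admissible. The deformations are stationary off $\Omega$ and end at $g^\flat_\e$.
\end{proof}

\subsection{From coloured families to polynomials}

\begin{pro}\label{p:alg}
Let $(g_\e)$ be a coloured family such that $g_\e$ is isotopic to $\pi$ for $\e\ne\emptyset$. Consider a product of $n$ intervals of the mesh, the $j$-th of which has colour $j$. Suppose that it contains finitely many disjoint affinely embedded copies of $B_2$, on each of which all the $g_\e$ equal $G(v,-\tau_0)$ for some switch $G$. Then the map obtained from $g_\emptyset$ by flipping these balls is polynomial.
\end{pro}

\begin{proof}
After a dilation and a translation, we may assume that $\ell=1$ and that the $g_\e$, as well as the given isotopies, equal $y'-c$ outside $[1,L-1]^n$. Here $L$ is an integer and $c\in(1,L-1)^p$.

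\smallskip
\emph{Step 1. The formula.} Let $M\gg L$ be an integer. For $x\in\bR^m\m\{0\}$ put $t=\|x\|$ and $X_l=x_l^2+t^{40}$. Put $\hat x_i=x_i$ for $i\le n$, and $\hat x_m=t^{12}x_m$. For $1\le j\le n$ and $1\le k\le L$, let $i$ be the colour of $(k-1,k)$, let $b_k=26M+14-2k$, and set
\[\xi_{jk}=X_j^M\,\hat x_i\,t^{-b_k},\qquad \eta_{jk}=X_j^{2M}(\hat x_i^2+t^{40})\,t^{-2b_k},\]
\[Y_j=\sum_k\frac{\eta_{jk}}{1+\eta_{jk}},\qquad z_j=\sum_k\frac{\xi_{jk}\eta_{jk}}{(1+\eta_{jk})^3},\qquad \mu(Y)=\prod_jY_j(L-Y_j).\]
Let $\tau=t^2x_m$ and $\rho=1+(\|x''\|/t^2)^{60}$. For a smooth map $P:\bR^{2n+1}\to\bR^p$ define
\begin{equation}\label{e:beta}
\beta=Y'-c+\rho\,x''+\mu^3P(Y,z,\tau).
\end{equation}
Only even powers of $t$ occur. If $P$ is a polynomial map, then so is $Q\beta$, where $Q>0$ is a product of powers of $t^2$ and of the $t^{2b_k}(1+\eta_{jk})$.

We measure vectors and forms as follows. Put $\vt_0=dt/t$ and $\vt_l=dx_l/\sqrt{X_l}$. At a given point choose $l_0$ with $|x_{l_0}|$ maximal, and declare the basis $\vt_0$, $\vt_l$ ($l\ne l_0$) orthonormal. The forms $\vt_{l_0}$, $d\log X_l$, $d\log(\hat x_i^2+t^{40})$, $d\hat x_i/(\hat x_i^2+t^{40})^{1/2}$ and $d\log\rho$ have bounds depending only on $m$.

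The estimates below are for $t\to0$, and their constants may depend on $M$ and $P$ unless we say otherwise. We have $dY_j=O(Y_j(L-Y_j))$ and $d\mu=O(\mu)$, while $z$, $dz$ and $d\log Q$ are bounded.

We shall choose $P$ so that the following holds for all small $x\neq 0$:

\smallskip
\noindent$(\star)$ \emph{the map $(e,W)\mapsto(\vt_0(W),\,e\beta+d\beta(W))$ is onto $\bR\times\bR^p$, and $(1,0)$ has a preimage which is bounded independently of $x$.}
\smallskip

This implies that $\beta$ is admissible on small spheres. Put $f_N=t^{2N}Q\beta$. For the bounded preimage $(e,W)$ we get $df_N(W)=(2N+O(1))f_N$. So if $|N|$ is large, the image of $df_N$ contains $f_N$, and $f_N$ is a submersion for small $x\ne0$. For a polynomial $P$ and large $N$, the maps $f=f_N$ and $\Psi(x)=f_{-N}(x/\|x\|^2)$ are polynomial, and they realize the open book of $\beta$ as in Definition \ref{d:poly}.

\smallskip
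\emph{Step 2. The region $\|x''\|\ge t^{3/2}$.} Dividing $\beta$ by $\rho\ge t^{-30}$ does not affect $(\star)$, and $\beta/\rho=x''+O(t^{30})$ together with its differential. Divide the $j$-th $\bR^p$-component of the map in $(\star)$ by $\sqrt{X_{p+j}}\ge t^{20}$. For $x''$ in place of $\beta$, the resulting map has a bounded right inverse: use the Euler field with $e=-1$, and the vectors $\sqrt{X_{p+j}}\,\partial/\partial x_{p+j}$ with $e=0$. The perturbation is $O(t^{10})$, so $(\star)$ holds.

\smallskip
\emph{Step 3. The region $\|x''\|\le t^{3/2}$, $\mu\le t^7$.} If $|x_j|\le t^{14}$ then all $\eta_{jk}\le t^M$, and if $|x_j|\ge t^{12}$ then all $\eta_{jk}\ge t^{-M}$. In both cases $dY_j=O(t^M)$, and we put $s_j=0$. Otherwise $j\ne l_0$, and logarithmic differentiation gives
\begin{equation}\label{e:dY}
dY_j=s_j\omega_j,\qquad s_j=4M\sum_k\frac{\eta_{jk}}{(1+\eta_{jk})^2},\qquad \omega_j=\operatorname{sign}(x_j)\vt_j-13\vt_0+O(L/M).
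\end{equation}
Here the implied constant depends only on $m$.

In this region $l_0\notin\{p+1,\dots,2p\}$. Write $d(\rho x_{p+j})=\sigma_j\vt_j'$, where
\[\sigma_j=\rho\sqrt{X_{p+j}}\ge t^{20},\qquad \vt_j'=\vt_{p+j}+\frac{x_{p+j}}{\sqrt{X_{p+j}}}\,d\log\rho.\]
Modulo $\vt_0$, the $\vt_j'$ are obtained from the $\vt_{p+j}$ by a matrix $I+ab^{\mathsf T}$, where $a_j$ and $b_j$ have the sign of $x_{p+j}$. This matrix is bounded independently of $M$, and its determinant is at least $1$.

So for large $M$ the forms $\vt_0$, $\vt_j'$ and $\omega_j$ ($j\le p$, when defined) are uniformly linearly independent. The same then holds for $\vt_0$ and the forms $(s_j\omega_j+\sigma_j\vt_j')/(s_j+\sigma_j)$. Since $\mu^3\le t^{21}$, the latter differ from $d\beta_j/(s_j+\sigma_j)$ by $O(t)$. This proves $(\star)$, with $e=0$.

\smallskip
\emph{Step 4. The region $\mu\ge t^7$.} Here $t^{14}<|x_j|<t^{12}$ for all $j\le n$, and $l_0=m$. Moreover $Y_j(L-Y_j)\gtrsim t^7$ forces $|x_j|=t^{13+O(L/M)}$. For large $M$ it follows that
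\[t^{4.1}\le\eta_{j,k+1}/\eta_{jk}\le t^{3.9}.\]
Fix $j$ and put $q_k=\min(\eta_{jk},\eta_{jk}^{-1})$. Choose $k$ with $q_k$ maximal, and let $q'$ be the largest of the other values. Then $q_kq'\le t^{3.9}$, $q'\le t^{1.95}$ and $s_j\asymp q_k$. Either $q_k\ge t^{2.05}$, or all the $\eta_{jk}$ lie on the same side of $1$ and $q_k\asymp Y_j(L-Y_j)$. Thus
\begin{equation}\label{e:s}
s_j\gtrsim\min(t^{2.05},\mu)\ge t^7.
\end{equation}

Let $\e=\{i\mid x_i<0\}$. Define a $C^1$ function $\zeta_\e$ on $[0,L]$ by $\zeta_\e(y)=\pm((y-k+1)(k-y))^{3/2}$ on each $[k-1,k]$, with the minus sign when the colour of that interval is in $\e$. We claim that
\begin{equation}\label{e:z}
z_j=\zeta_\e(Y_j)+O(t^{2.9}),\qquad dz_j=(\zeta'_\e(Y_j)+o(1))\,dY_j+O(t^{2.9}).
\end{equation}
Indeed, for the chosen $k$ put $u=\eta_{jk}/(1+\eta_{jk})$. We have $\xi_{jk}=\pm\sqrt{\eta_{jk}}\,(1+O(t^{13}))$. Therefore, together with differentials,
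\[Y_j=k-1+u+O(q'),\qquad z_j=\zeta_\e(k-1+u)+O(q'^{3/2}+t^{13}).\]
Within distance $O(q')$ of $k-1+u$, the derivative of $\zeta_\e$ is $O(q_k^{1/2})$. Since $q'^{3/2}\le q_k^{1/2}q'\le t^{2.9}$, the claim follows.

By \eqref{e:dY}, the functions $(Y,\log t)$ are local coordinates. The field $\partial/\partial\log t$ is bounded and $\partial/\partial Y_j=O(1/s_j)$. The term $\rho x''$ is $O(t^{12})$ and $\tau$ is $O(t^3)$, together with their differentials. Put
\[\bar g_\e(y)=y'-c+\mu(y)^3P(y,\zeta_\e(y),0),\]
with $\zeta_\e$ applied coordinatewise. Then \eqref{e:s} and \eqref{e:z} give
\[\beta=\bar g_\e(Y)+o(1),\qquad d\beta=(d\bar g_\e+o(1))\,dY+o(\min_js_j).\]
Consequently $(\star)$ holds over every compact subset of $[0,L]^n$ on which the $\bar g_\e$ are admissible.

\smallskip
\emph{Step 5. The choice of $P$.} If $\zeta_\e(y)=\zeta_{\e'}(y)$, then $g_\e$ and $g_{\e'}$ have the same germ at $y$, because the family is coloured. So there is a smooth map $\mathcal G(y,z)$, defined near the union of the graphs of the $\zeta_\e$, which equals $g_\e(y)$ near the graph of $\zeta_\e$.

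Over a switch ball, the graphs for different sets $\e\cap\{1,\dots,n\}$ are disjoint. Near them we replace $\mathcal G$ by
\[G\big(v,-\tau_0+\chi(v)(\tau'+\tau_0)\big),\]
where $\chi=1$ on $B_1$, $\chi=0$ near $\partial B_2$ and $\|d\chi\|\le2$. Here $\tau'=\tau$ on the graph where all $z_j>0$, and $\tau'=-\tau^2$ on the others. Since $\tau=t^2x_m$, we have $\tau'>0$ in the orthant $\e=\emptyset$ and $\tau'<0$ in all the other orthants.

The map $(\mathcal G-y'+c)/\mu^3$ vanishes near the boundary of $[0,L]^n$. Extend it by a cut-off to a smooth map $P_0(y,z,\tau)$. Let $P$ be a polynomial map which is $C^6$-close to $P_0$ on a large box, and which has the same $5$-jet at the finitely many points $(y_*,\zeta_\e(y_*),0)$, where $y_*$ is the centre of a switch ball.

Near such a centre, $s_j\asymp1$. Let $r$ be the weighted norm of $(v,\tau')$, so that $r\gtrsim t^3$. By \eqref{e:z}, the point $(Y,z,\tau)$ lies within $O(r^{0.9})$ of $(y_*,\zeta_\e(y_*),0)$. Hence $\beta=G(v,\tau')+O(r^4)$, together with its differential. Moreover $d\log|\tau'|$ is a constant multiple of $\vt_0$, up to $o(1)$.

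After the weighted dilation by $1/r$, the error becomes $O(r)$, and $\Lambda_G$ is onto on the weighted unit sphere. This gives $(\star)$ for $r\le r_0$, where $r_0>0$ is uniform for $P$ near $P_0$. Away from the centres, the $\bar g_\e$ are admissible for $P=P_0$, hence for $P$ close enough to $P_0$, and Step 4 applies. So $(\star)$ holds everywhere.

\smallskip
\emph{Step 6. The isotopy type.} The estimates hold uniformly while $P$ moves linearly to $P_0$. They also hold while the term $\rho x''$ is switched off over the box $\Pi=[\frac12,L-\frac12]^n$ by a cut-off in $Y$, and while $\tau$ is changed to $\pm t^3$ over $\Pi$. Let $\beta_1$ be the resulting map on a small sphere, and let $\beta_0$ be the same map with $P=0$.

When $P=0$, Step 3 does not need the hypothesis $\mu\le t^7$. So Steps 2 and 3 show that $u(Y'-c)+\rho x''$ is admissible on small spheres for all $u\in[0,1]$. Hence $\beta_0$ is isotopic to $x''$, and so to $U$.

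On each orthant of the sphere, use the coordinates $\log|x_j|\in[14\log t,12\log t]$, $j\le n$. By \eqref{e:dY}, the gradient of $Y_j$ makes a small angle with the $j$-th axis, and $Y_j$ runs from nearly $0$ to nearly $L$ along that axis. Thus $Y$ is an injective local diffeomorphism: to separate two points, take the $j$ for which their coordinates differ most. Its image contains $\Pi$ by the Poincar\'e--Miranda theorem.

We obtain $2^m$ disjoint charts of $\beta_0$. The map $\beta_1$ is the result of implanting the $g_\e$ in them, with modified profiles in the switch balls. For $\e\ne\emptyset$ these profiles are negative on $B_1$, so the implant can be removed by an isotopy. For $\e=\emptyset$ they are positive. By (C2), $\beta_1$ is isotopic to the flipped $g_\emptyset$ or to its mirror image. In the latter case we compose $\beta$ with a reflection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
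Take the family of Proposition \ref{p:family}. For small $\ell$, the box $\Gamma$ contains a product of intervals of colours $1,\dots,n$. All the $g_\e$ agree on $\Gamma$. By the disc theorem, a common isotopy and a common positive factor, both supported in $\Gamma$, put the switch balls in the position required by Proposition \ref{p:alg}. That proposition gives the result.
\end{proof}

\section{Classes of polynomial open books in codimension two}\label{s:classes}

In this section $p=2$, $\bR^2=\bC$, and $|\cdot|$ denotes the modulus of a complex number.

\subsection{A family of mixed polynomials}
Let $n=4+l+2j$ with $j\in\{0,1\}$, and let $v=(a,b,s,w)\in\bC^2\times\bR^l\times\bC^j$. For a non-degenerate real quadratic form $q(s)$ put
\begin{equation}\label{e:G}
G(v,\tau)=(|a|^2+\|s\|^2)\,a-b^2\bar a-(\tau+q(s))\,b+w^2,
\end{equation}
where the last term is absent if $j=0$. We give $a,b,s$ the weight $1$ and $w$ the weight $3/2$.

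\begin{lem}\label{l:circle}
For $c\ge0$, let $G^c=G+ca$. Then $\Lambda^c=(G^c,d_vG^c)$ fails to be onto exactly where $a=s=w=\tau=0$ and $|b|^2=c$. In particular $G$ is a switch.
\end{lem}

\begin{proof}
If $w\ne0$, the $w$-derivative is onto, so let $w=0$. Multiplying $(a,b)$ by $e^{i\varphi}$ multiplies $G^c$ by $e^{i\varphi}$. Hence $\Lambda^c$ is onto where $G^c\ne0$.

At a zero with $b=0$ we have $a=0$ and $d_vG^c=(\|s\|^2+c)\,da-(\tau+q)\,db$. This is onto unless $c=0$ and the point is the origin.

For $b\ne0$ write $b=re^{i\varphi}$ and $a=(\alpha_1+i\alpha_2)e^{i\varphi}$. For any $w$ we have $e^{-i\varphi}G^c=u_1+iu_2$, where
\begin{equation}\label{e:u}
\begin{aligned}
u_1&=\alpha_1(|a|^2+\|s\|^2+c-r^2)-(\tau+q)r+\re(e^{-i\varphi}w^2),\\
u_2&=\alpha_2(|a|^2+\|s\|^2+c+r^2)+\im(e^{-i\varphi}w^2).
\end{aligned}
\end{equation}
At a zero with $w=0$ we have $\alpha_2=0$, and surjectivity fails exactly when $d_vu_1=0$. The equations $u_1=\partial_ru_1=0$ give $\alpha_1=0=\tau+q$. The remaining ones then give $s=0$ and $r^2=c$.
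\end{proof}

\begin{lem}\label{l:slices}
{\rm(a)} $G_{|S^n}$ is isotopic to $U$.

{\rm(b)} For $\tau\ne0$, the zero set of $G(\cdot,\tau)$ is connected if $j=1$ or if $q$ is indefinite. For $n=4$ it is the disjoint union of a plane and an annulus.
\end{lem}

\begin{proof}
(a) By Euler's relation, it suffices to deform $G$ through weighted homogeneous submersions of $\bR^m\m\{0\}$. Put $A=|a|^2+|b|^2+\|s\|^2$. Then
\[G=Aa-(\tau+q+2\re(\bar ab))\,b+w^2.\]
A path of changes of the coordinate $\tau$ takes this to $Aa-\tau b+w^2$. Next replace $A$ by $A+\lambda(A^6+\tau^6+|w|^8)^{1/6}$, for $0\le\lambda\le1$. For $\lambda>0$ this coefficient is positive and non-decreasing in $|a|$, so the $a$-derivative is invertible. We may therefore scale the other terms to zero, and we end with a positive multiple of $a$.

(b) If $j=1$, the zero set is a double cover of $\bR^{n-2}$ with non-empty branch locus. Let $j=0$. The zeros with $a\ne0$ are dense in the zero set. They are given by $b=ka$, where
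\[|a|^2(1-k^2)+\|s\|^2-(\tau+q)k=0.\]
This equation has one positive and one negative root, so we get two connected sheets, each diffeomorphic to $\bC^*\times\bR^l$. If $q$ is indefinite, there is a zero with $a=0$, $b\ne0$ and $\tau+q=0$. There $dq\neq0$, so $\alpha_1$ is a local coordinate on the zero set and $k=r/\alpha_1$ takes both signs. This joins the two sheets. If $n=4$, the only zero with $a=0$ is the origin, which completes one sheet to a plane.
\end{proof}

\subsection{The classes of these switches}
The real part gives a fibration $V_{m,2}\to S^n$, and an exact sequence
\[\bZ/2=\pi_n(S^{n-1})\longrightarrow\pi_n(V)\stackrel{\deg}{\longrightarrow}\bZ.\]
Let $\nu$ be the image of the generator of $\bZ/2$. If $n$ is even then $\deg=0$, because the Euler class of $S^n$ is non-zero.

For $n=4$ we use the single polynomial \eqref{e:G}. For $n\ge6$ we use two of them. The first, $G_1$, has $j=1$ and any form $q_0$. The second, $G_0$, has $j=0$ and $q=q_0+\re(w^2)$, where $w$ is now counted as two more variables $s$. With each $G$ we also use the switch $G(v,-\tau)$, whose class is $-\delta(G)$.

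\begin{pro}\label{p:classes}
If $n=4$ or $n\ge6$, every element of even degree in $\pi_n(V)$ is a sum of classes of these switches.
\end{pro}

\begin{proof}
Let $\Sigma$ be the circle of Lemma \ref{l:circle} for $c=1$. By that lemma, $\delta(G)$ is the class of $\Lambda^1$ on a large sphere.

Consider any map $\Lambda:\bR^m\to\operatorname{Hom}_\bR(\bR^m,\bC)$ which is onto off $\Sigma$, and write $e^{-i\varphi}\Lambda=R_1+iR_2$ near $\Sigma$. Suppose that, along $\Sigma$, we have $R_1=0$ and the $m\times m$ matrix
\[\mathcal M(\varphi)=dR_1+R_2\otimes d\varphi\]
is invertible. We claim:

\smallskip
\noindent$(\dagger)$ \emph{Two such maps, with $\det\mathcal M$ of the same sign, have equal classes if their loops $\mathcal M$ are homotopic in $GL_m(\bR)$. Otherwise their classes differ by $\nu$.}
\smallskip

Indeed, let $X=\operatorname{Hom}_\bR(\bR^m,\bC)\m\{0\}$. It is $(2m-2)$-connected, $V$ is $(m-3)$-connected, and $X\m V$ is the manifold of maps of rank one, of codimension $m-1$. Since $m\le2m-5$, homotopy excision \cite[Proposition 4.28]{Ha} identifies $\pi_n(V)=\pi_m(X,V)$ with $\pi_m$ of the Thom space of the normal bundle of $X\m V$.

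The map $\Lambda$ is transversal to $X\m V$ along $\Sigma$. By the Pontryagin--Thom construction, its class is determined by $\Lambda_{|\Sigma}=ie^{i\varphi}R_2$ and by the normal isomorphism $dR_1 \bmod R_2$. Both are read off from $\mathcal M$, since $R_2=\mathcal M(\partial_\varphi)$. Twisting the normal isomorphism by an essential loop adds the composite of the suspended Hopf map with the inclusion of a fibre sphere, and this is $\nu$. This proves $(\dagger)$.

For $\Lambda^1$ we have $R_1=(u_1,\,d_vu_1-u_2d\varphi)$, and $R_2=(0,2d\alpha_2)$ on $\Sigma$. By \eqref{e:u}, $\mathcal M$ acts by
\begin{gather*}
\partial_\tau\mapsto(-1,-dr),\qquad\partial_{\alpha_1}\mapsto(0,-2dr),\qquad\partial_r\mapsto(0,-2d\alpha_1),\\
\partial_{\alpha_2}\mapsto(0,-2d\varphi),\qquad\partial_\varphi\mapsto(0,2d\alpha_2),
\end{gather*}
and on the other variables by the Hessian of $-q(s)+\re(e^{-i\varphi}w^2)$. So it is invertible. These frames differ from the Cartesian ones by one turn in each of the $a$- and $b$-planes, which is a null-homotopic loop. The $w$-block makes one turn. Hence $\mathcal M$ is null-homotopic exactly when $j=0$. For $n\ge6$ we conclude that $\delta(G_1)-\delta(G_0)=\nu$.

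For $n=4$ we compare $\Lambda^1$ with
\[\Lambda'(e,\dot a,\dot b)=ib\,e+a\,\dot a+(|b|^2-1\pm i\tau)\,\dot b,\]
where the sign is chosen to match that of $\det\mathcal M$. The class of $\Lambda'$ is zero, since the constant $-1$ can be moved to $+1$ without degeneration on a large sphere. Its loop $\mathcal M$ makes three turns: two come from the factor $e^{-i\varphi}$ on $\bC^2$, and one from the coframe $(dr,d\varphi)$. So this loop is essential, and $\delta(G)=\nu$.

Finally, $\re\Lambda^1=\cos\varphi\,R_1-\sin\varphi\,R_2$ vanishes only at the points $\varphi=0,\pi$ of $\Sigma$. Its derivatives there are $+(dR_1-R_2\otimes d\varphi)$ and $-(dR_1-R_2\otimes d\varphi)$. For odd $n$ their determinants have the same sign, so $\deg\delta(G)=\pm2$. The exact sequence finishes the proof.
\end{proof}

\subsection{Fibered knots}

\begin{thm}\label{t:main}
Let $n=4$ or $n\ge6$. Every open book on $S^n$ with connected binding of codimension $2$, whose page $F$ has odd Euler characteristic, is polynomial. If $n$ is even, the condition on $F$ always holds.
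\end{thm}

\begin{proof}
Let $g$ define the open book, with $u=\re g$ a Morse function. The map $y\mapsto u(y)y+\operatorname{grad}u(y)$ has degree $\deg\gamma(g)$. It points in the direction $-y$ exactly at the critical points of $u$ in $\{u<0\}$. Modulo $2$, their number is $1+\deg\gamma(g)$ by the Lefschetz formula, and it is $\chi(\{u\le0\})$ by Morse theory. The set $\{u\le0\}$ is the union of the pages over a half-circle, so it has the homotopy type of $F$. Thus $\chi(F)$ is odd if and only if $\deg\gamma(g)$ is even. This proves the last assertion, and shows that Proposition \ref{p:classes} applies to $\pm\gamma(g)$.

Let $G$ be one of our switches and let $\tau_0$ be small. By Lemma \ref{l:slices}(a), projection along the weighted rays embeds the two slices $(\bR^n,G(\cdot,\pm\tau_0))$ in a copy of $U$, as its two open hemispheres. The equator is transversal to the binding. Puncture this copy of $U$ at a point of the binding in the lower hemisphere, choosing the plane component if $n=4$. By (C1) we obtain an orientation preserving embedding of $(B_3,G(\cdot,\tau_0))$ in a chart of $g$. Replace $\tau_0$ by a profile which equals $\tau_0$ near $\partial B_3$ and $-\tau_0$ near $B_2$. This creates a switch ball, and flipping it restores $g$ up to isotopy.

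By Proposition \ref{p:classes}, we can do this in finitely many disjoint charts so that the resulting map $g'$ has $\gamma(g')=0$. For $n=4$ at most one chart is needed. It remains to find a ball $D$ for $g'$ as in Theorem \ref{t:general}.

Outside the switch balls, the binding $K'$ of $g'$ is the connected sum of $K$ with copies of the zero sets of the slices $G(\cdot,-\tau_0)$. By Lemma \ref{l:slices}(b), it is connected if $n\ge6$. If $n=4$ and a switch is used, it consists of a main component and an annulus. The annulus inside the switch ball comes from the same slice, so it has the same two ends. The two annuli therefore form a torus component of $K'$.

Take a small chart centred at a point $\infty$ of the main component. Join it to the boundary of each switch ball by disjoint arcs in that component. Let $D$ be the union of the chart, the switch balls and thin tubes around the arcs, with corners rounded. This is a ball. Removing the arcs does not disconnect the main component; in dimension two this is because the arc joins different boundary circles. So (*) holds.

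We finally embed a neighbourhood of $D$ in $U$. A neighbourhood of each switch ball embeds in $U$ by Lemma \ref{l:slices}(a). Puncture $U$ at the image of a point of the attached arc just outside the ball, and apply (C1). The ball is then embedded in a chart of $U$, preserving orientation, and the initial part of its arc extends along the binding to the boundary of that chart. Use disjoint charts for the different balls, and join them by disjoint arcs of the binding to one more chart, which receives the chart at $\infty$. Every arc in a binding has a neighbourhood $[0,1]\times D^{n-3}\times D^2$ on which the map is the projection to $D^2$. Since the orientations agree, the embeddings extend over the tubes.

Theorem \ref{t:general} now shows that the flipped $g'$, and hence $g$, is polynomial.
\end{proof}

\begin{cor}\label{c:knots}
Let $n=4$ or $n\ge6$, and let $K\subset S^n$ be a smooth submanifold of codimension $2$ which is a homotopy sphere, or just a $\bZ/2$-homology sphere. The following are equivalent:
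\begin{enumerate}
\item[(a)] $K$ is fibered;
\item[(b)] $K$ is isotopic to the link of an isolated critical point of a polynomial map $(\bR^{n+1},0)\to(\bR^2,0)$;
\item[(c)] $K$ is isotopic to the smooth binding of an open book at infinity induced by $\Psi/\|\Psi\|$, for a polynomial map $\Psi:\bR^{n+1}\to\bR^2$ with bounded singular locus.
\end{enumerate}
\end{cor}

\begin{proof}
(b) $\Rightarrow$ (a) is Milnor's theorem, and (c) $\Rightarrow$ (a) is clear. Assume (a). By Theorem \ref{t:main}, it suffices to check that $\chi(F)$ is odd when $n=2d+1$. By duality, the reduced mod $2$ Betti numbers of $F$ in degrees $i$ and $2d-i$ agree. The intersection form on $H_d(F;\bZ/2)$ is non-degenerate, and it is alternating because $F$ is stably parallelizable. So its rank is even, and $\chi(F)$ is odd.
\end{proof}

\begin{exam}
For $d\ge3$, every unimodular integer matrix is the Seifert matrix of an open book on $S^{2d+1}$ with $(d-2)$-connected binding, whose page is a bouquet of $d$-spheres up to homotopy \cite{Du}. By Theorem \ref{t:main}, every unimodular matrix of even size is therefore the Seifert matrix of a real isolated critical point $(\bR^{2d+2},0)\to(\bR^2,0)$.
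\end{exam}

\begin{rem}
Our method does not cover disconnected bindings, or pages of even Euler characteristic when $p=2$. For $n=5$, and for $p\ge3$, we have only treated the case $\gamma=0$. We do not know whether any of these restrictions is necessary.
\end{rem}

\end{document}
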